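\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{{\rm E}}
\newcommand{\T}{{\sf T}}
\newcommand{\lt}{\rightsquigarrow}
\newcommand{\sS}{\mathsf S}
\newcommand{\sC}{\mathsf C}
\newcommand{\sH}{\mathsf H}
\newcommand{\sD}{\mathsf D}
\newcommand{\sM}{\mathsf M}
\newcommand{\sW}{\mathsf W}
\newcommand{\sB}{\mathsf B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}

\title{A Random Matrix Theory of Backpropagation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
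We consider a fully connected non-linear network of any fixed depth. All its layers are trained by any fixed number of gradient steps on one dataset, with steps large enough to move the preactivations by order one. We prove that, when the input dimension, the widths and the number of samples grow proportionally, the training and testing errors converge at every step to deterministic limits given by an explicit recursion. The same recursion gives the limiting spectral measures of all weight matrices, of all Gram matrices of activations and of the tangent kernel, as well as the outliers of the inner weight matrices. These results follow from a general calculus for random matrices built by repeated matrix products and entry-wise non-linearities. As an application, we exhibit a setting in which one gradient step leaves the limiting spectrum of the first layer bounded if there is one hidden layer, and makes it unbounded if there are more.
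\end{abstract}

\section{Introduction}

Louart, Liao and Couillet \cite{LLC} showed that random matrix theory predicts the performance of a neural network whose width, input dimension and number of samples are large and comparable. Their network has one hidden layer, which is drawn at random and never trained. Their stated further goal was to understand networks with several layers after finitely many steps of backpropagation.

Untrained networks are now well understood in this proportional regime, both for spectra \cite{PW,BP,FW} and for test errors \cite{MM,HL,LP,SCDL}. Much less is known after training, and the rigorous results concern one hidden layer. Small steps leave the limiting spectra unchanged \cite{WESDC}. The effect of one large step was studied in \cite{Ba,MLHD}, and by the replica method in \cite{Cui}. At the maximal step size, Dandi et al.\ \cite{Dandi} obtain the spectrum of the features and the error of a ridge readout after one step, when that step uses a separate batch of superlinear size. Moniri and Hassani \cite{MH} treat two steps below the maximal size and leave the maximal size open. Demir and Do\u gan \cite{DD} study online training, where no sample is used twice. For deep networks, Lauditi, Pehlevan and Bordelon \cite{LPB} compute outliers by dynamical mean-field theory in two cases: non-linear networks of infinite width, and linear networks in the proportional regime.

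Two general rigorous methods follow many steps of training. Tensor programs \cite{YH} let the widths grow with a bounded number of samples (see also \cite{BoP}). State evolution \cite{CCM,HI} lets the dimension and the number of samples grow with bounded widths. In both, each large random matrix is applied to a bounded number of vectors. In the proportional regime, a single forward pass applies each weight matrix to a number of vectors comparable to its dimension. The next step then multiplies this same matrix by non-linear functions of itself.

\medskip

This article removes that restriction, and its contribution has two parts. The first is a calculus. We attach to a large random matrix a limit, which is a square integrable variable on a fixed probability space. Theorem~\ref{th:calculus} computes the limits of entry-wise functions and of matrix products. Theorem~\ref{th:spectrum} shows that the same limit, read as an operator, determines the spectrum of the matrix.

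The second part applies the calculus to backpropagation, at any fixed depth, for any fixed number of steps, at the maximal step size and with the samples reused. Theorem~\ref{th:perf} gives the training and testing errors. Theorem~\ref{th:net} gives the spectra of the weights, of the Gram matrices and of the tangent kernel. To our knowledge these are the first exact asymptotics for trained deep non-linear networks that learn features in the proportional regime. The spectral results are new already for one hidden layer and two steps.

\medskip

Several of our tools come from earlier work. Sums indexed by graphs and their Gaussian limits go back to Janson and Nowicki \cite{JN}. With one root, they were used by Jones and Pesenti \cite{JP} to analyze iterations on vectors. With two roots, they are the graph matrices of \cite{AMP}. Potechin and Xu \cite{PX}, and \cite{CPTX}, observed for particular families of graph matrices that concatenation of graphs corresponds to orthogonal polynomials and to freeness. Lemma~\ref{lem:prime} is a statement of that kind. A single entry-wise map was analyzed by graph methods in \cite{DM,SW}, and the reduction to polynomial non-linearities is familiar from message passing \cite{BLM}. The limiting operators form a semicircular system in the sense of Shlyakhtenko \cite{Sh}. What we add is one limit space on which entry-wise maps and matrix products both act continuously, so that they can be iterated.

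\medskip

Section~\ref{sec:model} defines the model. Section~\ref{sec:results} states the results and Section~\ref{sec:outcomes} draws some consequences. The proofs are in Section~\ref{sec:proofs}, and Section~\ref{sec:conclusion} lists what remains open. Standard facts are collected in the appendix.

\medskip

{\it Notations:} $\|\cdot\|$ is the Euclidean or operator norm, $\|\cdot\|_F$ the Frobenius norm and $\odot$ the entry-wise product. With $N$ the sum of all dimensions, we put $|u|=\|u\|/\sqrt N$ for vectors and $|Z|=\|Z\|_F/N$ for matrices. For $N\times N$ matrices, $\tau_N=\frac1N\tr$ and $\|Y\|_m=\tau_N((Y^*Y)^{m/2})^{1/m}$. ``With high probability'' means with probability tending to one.

\section{System Model}\label{sec:model}

The training set consists of inputs $X=[x_1,\dots,x_T]\in\RR^{p\times T}$ and labels $y\in\RR^T$. The network has $L\ge1$ hidden layers of widths $n_1,\dots,n_L$, and $n_0=p$. Its parameters are $W^l\in\RR^{n_l\times n_{l-1}}$ and $\beta\in\RR^{n_L}$. With $\Sigma^0=X$, the forward pass is
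\begin{align*}
H^l=\frac{W^l\Sigma^{l-1}}{\sqrt{n_{l-1}}},\qquad \Sigma^l=\sigma(H^l),\qquad r=\frac{(\Sigma^L)^\T\beta}{n_L}-y,\qquad E_{\rm train}=\frac{\|r\|^2}{T}.
\end{align*}
The error $E_{\rm test}$ is defined in the same way from a test set $(\hat X,\hat y)$ of size $\hat T$. The backward pass is
\begin{align*}
D^L=\sigma'(H^L)\odot\beta r^\T,\qquad D^l=\sigma'(H^l)\odot\frac{(W^{l+1})^\T D^{l+1}}{\sqrt{n_l}}\quad(l<L).
\end{align*}
For a fixed $\eta>0$, one training step is
\begin{equation}\label{eq:gd}
W^1\leftarrow W^1-\eta\frac{D^1X^\T}{\sqrt T},\qquad
W^l\leftarrow W^l-\eta\frac{D^l(\Sigma^{l-1})^\T}{T\sqrt{n_{l-1}}}\quad(l\ge2),\qquad
\beta\leftarrow\beta-\eta\frac{\Sigma^Lr}{T}.
\end{equation}
This is gradient descent on $\frac12E_{\rm train}$, with step size $\eta n_L\sqrt{pT}$ for $W^1$ and $\eta n_L$ for the other parameters. It is the maximal update scaling of \cite{YH}, with the first layer scaled as in \cite{Ba,Dandi}. A subscript $t$ denotes the value after $t$ steps.

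Let $B^l$ be defined as $D^l$, with $r$ replaced by the vector of ones. The tangent kernel is
\[
K=\frac{(\Sigma^L)^\T\Sigma^L}{n_L}+\sum_{l=1}^L\frac{(B^l)^\T B^l}{n_l}\odot\frac{(\Sigma^{l-1})^\T\Sigma^{l-1}}{n_{l-1}} .
\]

The sources of randomness in the next two assumptions are mutually independent. Their laws are fixed and have finite moments of all orders.

\begin{assumption}[Initialization]\label{ass:W}
Each $W^l_0$ has i.i.d.\ entries of mean zero and variance one. The vector $\beta_0$ has i.i.d.\ entries.
\end{assumption}

\begin{assumption}[Data]
We have $X=\diag(\chi_1,\dots,\chi_p)\,\Xi$ and $y_\mu=g(p^{-1/2}\sum_k X_{k\mu}\theta_k,\epsilon_\mu)$. Here $\Xi$ has i.i.d.\ entries of mean zero and variance one, the pairs $(\chi_k,\theta_k)\in\RR\times\RR^d$ are i.i.d.\ with $\chi_k$ bounded, and the noises $\epsilon_\mu$ are i.i.d. The Borel function $g$ has at most linear growth. It is continuous at almost every value of $(\zeta,\epsilon)$, where $\zeta\sim\mathcal N(0,\EE[\chi^2\theta\theta^\T])$ is independent of $\epsilon$. The test set uses the same $(\chi_k,\theta_k)$ and independent $\hat\Xi,\hat\epsilon$ with the same entry laws.
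\end{assumption}

\begin{assumption}[Function $\sigma$]
The function $\sigma$ has a bounded continuous derivative.
\end{assumption}

\begin{assumption}[Growth Rate]\label{ass:growth}
The dimensions $p,n_1,\dots,n_L,T,\hat T$ tend to infinity and their ratios converge in $(0,\infty)$. The numbers $L,d,\eta$ are fixed.
\end{assumption}

\section{Main Results}\label{sec:results}

\subsection{The limit space}

The calculus holds in the following general setting. There are finitely many \emph{types}, at least three. Type $a$ has an index set $I_a$ of size $n_a$. These sets are disjoint, $N=\sum_an_a$, and $n_a/N\to\kappa_a>0$. Each index $i$ carries a \emph{mark} $\omega_i$, and each unordered pair of indices of different types carries a mark $\omega_{ij}$. The marks are independent random vectors whose laws depend only on the types. A \emph{decoration} is a real function of a mark with all moments finite. A \emph{seed} is a matrix $W=(w(\omega_{ij}))_{i\in I_a,j\in I_b}$, where $w$ is a centered decoration.

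For the network, the types are the layers $0,\dots,L$, the training samples $s$ and the test samples $\hat s$. The seeds are $W_0^l,\Xi,\hat\Xi$ and their transposes. The marks of the indices are $(\chi_k,\theta_k)$, the entries of $\beta_0$ and the label noises. All other marks are constant.

A \emph{diagram} $G$ is a finite simple graph with typed vertices, whose edges join different types, and with an ordered set of distinguished vertices called \emph{roots}. Each vertex has a decoration $f_v$ and each edge has a centered decoration $h_e$. We require $f_v$ to be centered if $v$ is isolated and is not a root. If $G$ has $m$ non-root vertices and $\mathbf i$ assigns distinct indices of the right types to the roots, put
\[
G_N(\mathbf i)=N^{-m/2}\sum_\iota\prod_vf_v(\omega_{\iota(v)})\prod_eh_e(\omega_{\iota(e)}),
\]
where $\iota$ runs over the injective type-preserving labelings that extend $\mathbf i$. One root gives a vector and two roots give a matrix. Exchanging the two roots gives $G^\T$. A seed is a diagram with one edge.

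Call $G$ \emph{grounded} if every vertex is connected to a root. A \emph{diagram sum} is a finite linear combination of grounded diagrams. A \emph{piece} of a grounded diagram is a connected component of its non-root vertices, together with the edges attaching it to the roots. We view a piece as a diagram whose roots are decorated by $1$.

Give the roots $1,2,\dots$ independent marks $\omega_1,\omega_2,\omega_{12},\dots$. Independently, let $(\gamma_C)$ be the centered Gaussian family indexed by pieces, with covariance
\begin{equation}\label{eq:cov}
\EE[\gamma_C\gamma_{C'}]=\sum_\phi\ \prod_{v\text{ non-root}}\kappa_v\EE[f_vf'_{\phi(v)}]\ \prod_e\EE[h_eh'_{\phi(e)}].
\end{equation}
Here $\phi:C\to C'$ runs over the graph isomorphisms that preserve types and fix the roots, and $\kappa_v$ is the proportion of the type of $v$. Lemma~\ref{lem:clt} shows that \eqref{eq:cov} is a covariance. For a grounded diagram with pieces $C_1,\dots,C_m$, define
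\[
G_\infty=\prod_{v\text{ root}}f_v(\omega_v)\prod_{e\text{ between roots}}h_e(\omega_e)\ :\!\gamma_{C_1}\cdots\gamma_{C_m}\!:
\]
where the colons denote the Wick product. We often write $G$ for $G_\infty$.

Let $\xi_1$ consist of $\omega_1$ and the $\gamma_C$ with $C$ attached to root $1$ only. Let $\xi_{12}$ consist of $\omega_{12}$ and the $\gamma_C$ with $C$ attached to exactly the roots $1$ and $2$. By \eqref{eq:cov}, the variables $\xi_1,\xi_2,\xi_{12},\dots$ are independent. They describe a typical row, a typical column and their common entry. For roots of types $a,b$, put $L^2_a=L^2(\xi_1)$ and $L^2_{ab}=L^2(\xi_1,\xi_2,\xi_{12})$, with norms $|U|^2=\kappa_a\EE U^2$ and $|F|^2=\kappa_a\kappa_b\EE F^2$. Diagram sums are dense in these spaces, and in the corresponding $L^m$ for $m<\infty$ (Lemma~\ref{lem:wick}). By Wick's formula,
\begin{equation}\label{eq:inner}
\langle G,G'\rangle=\sum_{\phi:G\to G'}\ \prod_{\text{all }v}\kappa_v\EE[f_vf'_{\phi(v)}]\ \prod_e\EE[h_eh'_{\phi(e)}].
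\end{equation}
Diagrams whose roots differ in number or in type are declared orthogonal.

\begin{definition}[Limit of a random matrix]
Let $a\ne b$. Random matrices $Z\in\RR^{I_a\times I_b}$ have limit $F\in L^2_{ab}$, written $Z\lt F$, if for every $\varepsilon>0$ there is a diagram sum $G$ such that $|F-G_\infty|\le\varepsilon$ and, with high probability, $|Z-G_N|\le\varepsilon$. Limits in $L^2_a$ of vectors in $\RR^{I_a}$ are defined in the same way.
\end{definition}

\subsection{Main technical results}

Two kinds of matrix products appear in Section~\ref{sec:model}. For products normalized by the dimension, define
\[
F\star F'=\EE\big[F(\xi_1,\xi_2,\xi_{12})\,F'(\xi_2,\xi_3,\xi_{23})\,\big|\,\xi_1,\xi_3\big],\qquad F\star U=\EE[F\,U(\xi_2)\,|\,\xi_1].
\]
Products normalized by its square root require concatenation. Let $P$ have two roots, both decorated by $1$. Form $P\circ G$ by gluing the second root of $P$ to the first root of $G$, and put $P\circ G=0$ if their types differ. The junction stops being a root if $G$ has two roots, and remains the second root if $G$ has one.

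Let $W$ be a seed of types $(a,b)$. The first root of $W\circ G$ has a single neighbor, so \eqref{eq:inner} gives $\langle W\circ G,W\circ G'\rangle=\kappa_a\EE[w^2]\langle G,G'\rangle$. Hence $G\mapsto W\circ G$ extends to a bounded operator $\sC_W:L^2_{bc}\to L^2_{ac}$. Put
\[
\sS_W=\sC_W+\sC_{W^\T}^*:\ L^2_{bc}\to L^2_{ac}.
\]
Apart from the pieces attached only to its second root, $W\circ G$ has a single piece. So, given $\xi_2$, the variable $\sC_WF$ is a centered Gaussian of variance $\kappa_b\EE[w^2]\EE[F^2|\xi_2]$. The adjoint term accounts for the dependence on $W$ of the matrix being multiplied, like the Onsager term in message passing.

\begin{theorem}[Calculus of limits]\label{th:calculus}
Limits are unique and linear, and the following rules hold for distinct types $a,b,c$.
\begin{enumerate}
\item[(i)] A seed has limit $w(\omega_{12})$, and $(f(\omega_i))_{i\in I_a}\lt f(\omega_1)$ for every decoration $f$. If $Z\lt F$, then $Z^\T\lt F^\T$. If $u\lt U\in L^2_a$ and $v\lt V\in L^2_b$, then $uv^\T\lt U(\xi_1)V(\xi_2)$.
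\item[(ii)] Let $Z^1\lt F^1,\dots,Z^m\lt F^m$ be vectors or matrices of the same types. The joint empirical law of their entries converges in probability, in quadratic Wasserstein distance, to the law of $(F^1,\dots,F^m)$. If a Borel function $\varphi$ has at most linear growth and is continuous almost everywhere for this law, then, applying it entry-wise,
\[\varphi(Z^1,\dots,Z^m)\lt\varphi(F^1,\dots,F^m).\]
\item[(iii)] If $Z\lt F\in L^2_{ab}$ and $Z'\lt F'$, with $F'\in L^2_{bc}$ or $F'\in L^2_b$, then $ZZ'/n_b\lt F\star F'$.
\item[(iv)] If $W$ is a seed of types $(a,b)$ and $Z\lt F\in L^2_{bc}$, then $WZ/\sqrt N\lt\sS_WF$.
\end{enumerate}
\end{theorem}

No independence between $W$ and $Z$ is assumed in (iv). The operator $\sS_W$ sends functions of $\xi_1$ to functions of $\xi_1$. Applying (iv) to $u\mathbf 1^\T$ and averaging the columns therefore gives $Wu/\sqrt N\lt\sS_W[U(\xi_1)]$ for a vector $u\lt U$.

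\medskip

To obtain spectra, split a limit as
\[
F=\bar F+F^\circ,\qquad \bar F=\EE[F\,|\,\xi_1,\xi_2].
\]
The disconnected grounded diagrams span the functions of $(\xi_1,\xi_2)$, and the connected ones span the orthogonal complement. Let $\cF$ be the complex Hilbert space spanned by all connected diagrams with one or two roots, of any types. Thus $F^\circ\in\cF$.

A connected diagram $P$ with two roots is \emph{prime} if its roots are decorated by $1$, if it stays connected when either root is removed, and if no other vertex separates the roots. Seeds are prime. For a prime $P$, define $\sC_PG=P\circ G$ and $\sS_P=\sC_P+\sC_{P^\T}^*$ on $\cF$. The algebra $\cD=\bigoplus_aL^\infty_a$ acts on $\cF$ by multiplication by functions of $\xi_1$. Write $1_a$ for the unit of $L^\infty_a$ and $\Omega=\sum_a1_a\in\cF$.

\begin{proposition}[Limits as operators]\label{prop:fock}
The operators $\sS_P$ are bounded. On the von Neumann algebra $\cM$ that they generate with $\cD$, the state $\tau(x)=\langle x\Omega,\Omega\rangle$ is a faithful trace. The map $x\mapsto x\Omega$ extends to a unitary from $L^2(\cM,\tau)$ onto $\cF$, under which the transpose of a real element is its adjoint.
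\end{proposition}

We may thus regard $F^\circ$ as an operator affiliated with $\cM$, possibly unbounded. For $F\in L^2_{ab}$, define the probability measure $\nu_F$ by
\[
\int\psi\,d\nu_F=\kappa_b^{-1}\,\tau\big(1_b\,\psi(\kappa_a^{-1}F^{\circ*}F^\circ)\big).
\]

\begin{theorem}[Spectrum of a matrix with a limit]\label{th:spectrum}
Let $Z\lt F\in L^2_{ab}$.
\begin{enumerate}
\item[(i)] For each fixed $k$, the $k$-th largest singular value of $Z/\sqrt{n_an_b}$ converges in probability to that of the Hilbert--Schmidt operator with kernel $\bar F$, taken with respect to the laws of $\xi_1$ and $\xi_2$.
\item[(ii)] The empirical spectral measure of $Z^\T Z/n_a$ converges weakly in probability to $\nu_F$.
\item[(iii)] If $\psi$ is odd, bounded and continuous, and acts on singular values, then $\sqrt N\,\psi(Z/\sqrt N)\lt\psi(F^\circ)$.
\end{enumerate}
\end{theorem}

\subsection{Training and testing performance}

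The limiting network has parameters $\sW\in L^2_{1,0}$, $\sM^l\in L^2_{l,l-1}$ for $l\ge2$, and $\mathsf b\in L^2_L$. Initially, $\sW$ and $\mathsf b$ are the limits of $W_0^1$ and $\beta_0$, and $\sM^l=0$. Its label is $\mathsf y=g(\zeta,\epsilon)$, where $\zeta=\kappa_0^{-1/2}\sS_{\Xi^\T}[(\chi\theta)(\xi_1)]$ has law $\mathcal N(0,\EE[\chi^2\theta\theta^\T])$. Its forward and backward passes are
\begin{equation}\label{eq:pass}
\begin{aligned}
\sH^1&=\kappa_0^{-1/2}\big(\sS_{\Xi^\T}[\chi\sW^\T]\big)^\T,\\
\sH^l&=\kappa_{l-1}^{-1/2}\,\sS_{W_0^l}\,\sigma(\sH^{l-1})+\sM^l\star\sigma(\sH^{l-1}),\\
\mathsf r&=\sigma(\sH^L)^\T\star\mathsf b-\mathsf y,\qquad
\sD^L=\sigma'(\sH^L)\,\mathsf b(\xi_1)\,\mathsf r(\xi_2),\\
\sD^l&=\sigma'(\sH^l)\Big(\kappa_l^{-1/2}\,\sS_{(W_0^{l+1})^\T}\sD^{l+1}+\frac{\kappa_{l+1}}{\kappa_l}(\sM^{l+1})^\T\star\sD^{l+1}\Big),
\end{aligned}
\end{equation}
and its training step is
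\begin{equation}\label{eq:step}
\begin{gathered}
\sW\leftarrow\sW-\eta\kappa_s^{-1/2}\big(\chi\,\sS_\Xi[(\sD^1)^\T]\big)^\T,\\
\sM^l\leftarrow\sM^l-\eta\,\sD^l\star\sigma(\sH^{l-1})^\T,\qquad
\mathsf b\leftarrow\mathsf b-\eta\,\sigma(\sH^L)\star\mathsf r .
\end{gathered}
\end{equation}
The test residual $\hat{\mathsf r}$ is given by the forward pass with $\hat\Xi,\hat\epsilon$ in place of $\Xi,\epsilon$.

\begin{theorem}[Asymptotic performance of the trained network]\label{th:perf}
Let Assumptions~\ref{ass:W}--\ref{ass:growth} hold. For every fixed $t\ge0$,
\[
H^l_t\lt\sH^l_t,\quad D^l_t\lt\sD^l_t,\quad \beta_t\lt\mathsf b_t,\quad W^1_t\lt\sW_t,\quad \sqrt{n_{l-1}}\,(W^l_t-W^l_0)\lt\sM^l_t\ \ (l\ge2),
\]
and, in probability,
\[
E_{{\rm train},t}\to\EE[\mathsf r_t^2],\qquad E_{{\rm test},t}\to\EE[\hat{\mathsf r}_t^2].
\]
\end{theorem}

\subsection{Spectra of the trained network}

\begin{theorem}[Limiting spectra after training]\label{th:net}
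Let Assumptions~\ref{ass:W}--\ref{ass:growth} hold and fix $t\ge0$. Convergence of spectral measures is weak, in probability.
\begin{enumerate}
\item[(i)] For $1\le l\le L$, the spectral measure of $(\Sigma^l_t)^\T\Sigma^l_t/n_l$ converges to $\nu_{\sigma(\sH^l_t)}$. That of $(W_t^1)^\T W^1_t/n_1$ converges to $\nu_{\sW_t}$. The eigenvalues of order $N$ of these matrices are given by Theorem~\ref{th:spectrum}(i).
\item[(ii)] The spectral measure of $K_t$ converges to a deterministic probability measure.
\item[(iii)] For $l\ge2$, the spectral measure of $(W^l_t)^\T W^l_t/n_l$ has the same Mar\v cenko--Pastur limit as for $t=0$. Define $\mathsf A:L^2_{l-1}\to L^2_l$ by
\[
\mathsf AU=\kappa_{l-1}^{-1/2}\,\sS_{W_0^l}[U(\xi_1)]+\sM^l_t\star U .
\]
Suppose $\lambda>1+\sqrt{\kappa_l/\kappa_{l-1}}$ is not a singular value of $\mathsf A$. Then, with high probability, $W^l_t/\sqrt{n_{l-1}}$ and $\mathsf A$ have the same finite number of singular values above $\lambda$.
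\end{enumerate}
These limits, and the limiting errors in Theorem~\ref{th:perf}, are the same for all admissible laws of the entries of $W^l_0$ and $\Xi$.
\end{theorem}

Part (iii) establishes, for non-linear networks in the proportional regime, the picture of a fixed bulk with moving outliers that was derived in \cite{LPB} for the two cases recalled above.

\section{Practical Outcomes}\label{sec:outcomes}

\subsection{Gaussian equivalence during training}\label{sec:ge}

The map $P\mapsto\sS_P$ extends by continuity to the closed span of the primes, whose elements we also call primes. By \eqref{eq:rel} below, the joint moments of the $\sS_P$ and of $\cD$ depend on the primes only through the inner products among them and their transposes. Suppose that $P_1,\dots,P_m$ each have roots of distinct types and unit variance, and that $P_1,\dots,P_m,P_1^\T,\dots,P_m^\T$ are orthogonal. Then the $\sS_{P_j}$ have the same joint moments with $\cD$ as independent Gaussian seeds.

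A diagram whose pieces are all attached to both roots, with at least two pieces and with roots decorated by $1$, is prime. So every Hermite component of degree at least two in the Gaussian variables of $\xi_{12}$ acts on the spectrum as noise, with a variance profile depending on $(\xi_1,\xi_2)$. This is the linear-plus-noise principle known for untrained networks \cite{PW,DM}. It survives training provided that the Hermite expansion is made conditionally on the row and column variables.

\subsection{Depth creates spectral tails}

Here is a case where the recursion can be solved by hand. Take $\chi_k=1$, equal widths $n_l=n$, labels in $\{-1,1\}$, and uniform signs as entries of $\beta_0$. Let $\sigma$ be odd, increasing and not linear. For $z\sim\mathcal N(0,1)$, put
\begin{gather*}
q_1=1,\qquad q_{l+1}=\EE\,\sigma(\sqrt{q_l}z)^2,\qquad b_l=\EE\,\sigma'(\sqrt{q_l}z),\qquad v_l={\rm Var}\,\sigma'(\sqrt{q_l}z),\\
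\alpha_L=1,\qquad\rho_L=0,\qquad\alpha_{l-1}=b_l^2\alpha_l,\qquad\rho_{l-1}=b_l^2\rho_l+v_l(\alpha_l+\rho_l).
\end{gather*}
Let $\tilde W^l,\tilde\Xi$ and $\Gamma_l,\Gamma'_l\in\RR^{n\times T}$ be standard Gaussian matrices. Let $g_L=\mathbf 1$ and $g_l\sim\mathcal N(0,\alpha_lI_n)$ for $l<L$. All of these are independent. Define, omitting the first term when $l=L$,
\[
\tilde B^l=\frac{b_l}{\sqrt n}(\tilde W^{l+1})^\T\tilde B^{l+1}+\sqrt{v_l}\,\big(\diag(g_l)\Gamma_l+\sqrt{\rho_l}\,\Gamma_l'\big).
\]

\begin{corollary}[The first layer after one step]\label{cor:tails}
In this setting, $W^1_1/\sqrt n$ has the same limiting singular value distribution as $(\tilde W^1+\eta\tilde B^1\tilde\Xi^\T/\sqrt T)/\sqrt n$. For every $\eta>0$, this distribution has bounded support if $L=1$ and unbounded support if $L\ge2$.
\end{corollary}

The tail appears even if the weights, the data and $\sigma$ are all bounded. It arises because backpropagation through a second layer gives each neuron of the first layer its own Gaussian gain.

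\subsection{Other training rules}

The proof of Theorem~\ref{th:perf} only uses that training is a finite composition of the operations in Theorem~\ref{th:calculus}. It therefore gives the corresponding recursion with biases, momentum, losses with a Lipschitz derivative, or batches that contain each sample independently with a fixed probability. Theorem~\ref{th:spectrum}(iii) further allows a bounded continuous transformation of the singular values of the first-layer gradient. By Theorem~\ref{th:calculus}(ii), the activation $\max(x,0)$ is covered as long as the limiting preactivations have no atom at zero. We have not verified this last condition in general.

\section{Proof of the Main Results}\label{sec:proofs}

\subsection{Products of diagrams}

A \emph{combination} is a finite sum $\sum_G\alpha_G(N)G_N$ over fixed diagrams, grounded or not, with bounded deterministic coefficients. It is \emph{negligible} if the coefficients tend to zero.

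In $\EE[G_N(\mathbf i)^2]$, the centering conditions cancel every pair of labelings whose images differ. If $G$ has $m$ non-root vertices, $O(N^m)$ pairs remain. Hence combinations are bounded in $L^2$, and negligible ones tend to zero in $L^2$.

Consider a product $G_NG'_N$ in which some roots are shared and all roots carry distinct labels. We allow one shared root $k$ to be summed with weight $N^{-1/2}$, after which it counts as a non-root vertex. Expand the product in three steps.
\begin{enumerate}
\item Sort the pairs of labelings by their coincidences other than the shared roots. Each pattern merges some vertices of $G$ with vertices of $G'$, and their decorations multiply. Let $M$ be the set of merged vertices. The glued graph has $|M|$ fewer non-root vertices, which leaves a factor $N^{-|M|/2}$.
\item On each doubled edge, write $hh'=\EE[hh']+(hh'-\EE[hh'])$. The first term \emph{deletes} the edge and the second is a centered decoration.
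\item At each non-root vertex that is now isolated, split the decoration into its mean and a centered part. In the first term the label is free. We \emph{erase} the vertex, which gives a factor $N^{-1/2}(n_a-O(1))=(\kappa_a+o(1))N^{1/2}$.
\end{enumerate}
This is an exact expansion in diagrams. If $S$ is the set of erased vertices, the coefficient of a term is
\begin{equation}\label{eq:coef}
N^{(|S|-|M|)/2}\Big(\prod_{v\in S}\kappa_v\EE[f_vf'_v]\prod_{e\text{ deleted}}\EE[h_eh'_e]+o(1)\Big).
\end{equation}
A non-root vertex that belongs to only one factor keeps its edges, and is centered if it has none. Therefore, in every non-zero term,
\begin{equation}\label{eq:closed}
S\subset M\cup\{k\},\quad\text{and every edge of $G$ or $G'$ at a vertex of $S$ is doubled.}
\end{equation}
In particular, the neighbors of $S$ are merged vertices or shared roots.

\begin{lemma}[Gaussian limit]\label{lem:clt}
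Finitely many grounded diagrams, evaluated at roots taken from a fixed finite set of distinct indices, converge jointly in law and in all moments to the corresponding $G_\infty$. If $G^1,\dots,G^m$ have two roots of types $(a,b)$ and $\Phi$ is continuous with polynomial growth, the average of $\Phi(G^1_N(i,j),\dots,G^m_N(i,j))$ over $(i,j)$ converges in $L^2$ to $\EE\,\Phi(G^1_\infty,\dots,G^m_\infty)$. The same holds with one root.
\end{lemma}

\begin{proof}
No root is summed, so $S\subset M$. A product of combinations is thus a combination, and it is negligible if one factor is. In particular all moments are bounded.

Only the terms with $S=M$ are not negligible. Roots are never erased, so adding isolated roots to a diagram changes it by a negligible combination. We may therefore assume that all diagrams have the same roots. By \eqref{eq:closed}, if $S=M$ then $S$ is a union of pieces of $G$ and also of pieces of $G'$, and the merging is an isomorphism between these pieces. Summing \eqref{eq:coef} over the isomorphisms gives a factor \eqref{eq:cov} for each pair of pieces. In particular $\EE[C_NC'_N]$ converges to \eqref{eq:cov}, which is therefore a covariance.

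Up to a negligible combination, $G_NG'_N$ is thus a sum over the partial pairings of the pieces of $G$ with those of $G'$. Paired pieces are replaced by their covariance, the other pieces are kept, and the functions of the marks of the roots multiply. By Lemma~\ref{lem:wick}, $G_\infty G'_\infty$ obeys the same rule. Also $\EE G_N=\EE G_\infty$ for grounded $G$, since both vanish if $G$ has an edge. By induction, all joint moments converge.

Apply this to products of pieces multiplied by bounded non-negative functions of the marks of the roots. Gaussian laws are determined by their moments, so the pieces converge in law to the $\gamma_C$, jointly with any decorations of these marks. By the product rule, $G_N$ equals, up to a negligible combination, the polynomial in pieces and decorations that defines $G_\infty$. This gives convergence in law.

Finally, by exchangeability, the first two moments of the average are determined up to $o(1)$ by one pair and by two disjoint pairs of indices. The limits attached to disjoint pairs are independent, and bounded moments give uniform integrability.
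\end{proof}

We now embed diagrams in $N\times N$ matrices. Put $[G]=\diag(G_N)$ if $G$ has one root and $[G]=G_N/\sqrt N$ if it has two. Undefined entries, including the diagonal in the second case, are zero. Combinations of the matrices $[G]$ are defined as before. If $V$ has one root, the product rule above computes $[V][G]$.

\begin{lemma}[Multiplication by a prime]\label{lem:prime}
Let $P$ be a prime diagram and let $G$ have one or two roots. Then $[P][G]$ is a combination. If $G$ is grounded, then
\[
[P][G]=[P\circ G]+[\partial_PG]+\text{a negligible combination},
\]
where $\partial_PG$ is a diagram sum such that $\langle\partial_PG,G'\rangle=\langle G,P^\T\circ G'\rangle$ for all grounded $G'$. The diagrams of $\partial_PG$ have fewer vertices than $G$, and are connected if and only if $G$ is.
\end{lemma}

\begin{proof}
Suppose $G$ has one root. Every piece of $P$ is attached to both roots, so none can be paired with a piece of $G$. The product rule gives the claim with $\partial_PG=0$.

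Suppose $G$ has two roots. Denote the roots of $P$ by $(i,k)$ and those of $G$ by $(k,j)$, and first let $i\ne j$. Then $\sqrt N([P][G])_{ij}$ is a product in which $k$ is summed. Put $U=M\setminus S$.

If $k\notin S$, the coefficient is $O(N^{-|U|/2})$, and it is negligible unless $U$ is empty. In that case $S=M$ is closed under adjacency in the connected graph $P-k$ and does not contain $i$. Hence $M$ is empty, and the term is $P\circ G$.

If $k\in S$, the coefficient is $O(N^{(1-|U|)/2})$. By \eqref{eq:closed}, every path from $k$ to $i$ in $P$ leaves $S$ through a vertex of $U$. So $U$ is not empty and the coefficient is bounded. It is negligible unless $U=\{u\}$. Then $u$ lies on all these paths, and $u=i$ because $P$ is prime. Now $S$ is closed under adjacency in the connected graph $P-i$, so it contains all its vertices. By \eqref{eq:closed} again, $G$ consists of a copy of the graph $P^\T$, joined only at $u$ to the remainder $G-S$. The term is $G-S$ with roots $(u,j)$.

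Now let $i=j$. This root is then shared, and the coefficients of $([P][G])_{ii}$ are $O(N^{(|S|-|M|-1)/2})$. They are bounded, and negligible unless $S=M\cup\{k\}$. As before, $S$ then contains all vertices of $P-i$, and the term is the diagram $G-S$ with the single root $j$.

Define $\partial_PG$ as the sum of these terms $G-S$ over all such embeddings of $P^\T$, each weighted by the product in \eqref{eq:coef}. An isomorphism from $P^\T\circ G'$ to $G$ is the same thing as such an embedding together with an isomorphism from $G'$ to $G-S$. The weights in \eqref{eq:inner} factor accordingly, which proves the adjoint relation.
\end{proof}

\subsection{Proof of Theorem~\ref{th:calculus}}

By Lemma~\ref{lem:clt}, $|G_N|\to|G_\infty|$ in probability for every diagram sum. Hence $Z\lt F$ if and only if
\begin{equation}\label{eq:crit}
|Z-G_N|\to|F-G_\infty|\quad\text{in probability, for every diagram sum }G.
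\end{equation}
Uniqueness follows from \eqref{eq:crit}, and linearity from the definition.

(i) Only the outer product needs proof. Since $|uv^\T|=|u||v|$, it suffices to treat diagrams, and this is the product rule.

(ii) Fix a diagram sum $G$. Replace each $Z^j$ by a diagram sum within $\varepsilon$. This moves the empirical law of the entries of $(Z^1,\dots,Z^m,G_N)$, and the law of $(F^1,\dots,F^m,G_\infty)$, by $O(\varepsilon)$ in quadratic Wasserstein distance. By Lemma~\ref{lem:clt}, the first law therefore converges to the second. The function $(x,x')\mapsto(\varphi(x)-x')^2$ has quadratic growth and is continuous almost everywhere for the limit law. So its integral converges, which is \eqref{eq:crit}.

(iii) We have $|ZZ'/n_b|\le C|Z||Z'|$ and $|F\star F'|\le C|F||F'|$, so it suffices to treat diagrams $G,G'$. Then $Q=G\star G'$ is a diagram sum. By exchangeability and Lemma~\ref{lem:clt},
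\[
\EE\Big(\frac1{n_b}\sum_kG_N(i,k)G'_N(k,j)-Q_N(i,j)\Big)^2\to\EE\big[(G_{12}G'_{23}-Q_{13})(G_{14}G'_{43}-Q_{13})\big],
\]
where subscripts indicate roots. Given $(\xi_1,\xi_3)$, the two factors are independent and centered, so the limit is zero. The case of a vector is identical.

(iv) The operator $\sS_W$ is bounded, and $|WZ/\sqrt N|\le C|Z|$ for all $Z$ with high probability, by Lemma~\ref{lem:norm}. So it suffices to treat $Z=G_N$. This is Lemma~\ref{lem:prime} with $P=W$, in which no diagonal term occurs because $a\neq c$. \qed

\subsection{Proofs of Proposition~\ref{prop:fock} and Theorem~\ref{th:spectrum}}

For $N\times N$ random matrices $Y$ and $x\in\cF$, write $Y\lt x$ if for every $\varepsilon>0$ some linear combination $G$ of connected diagrams satisfies $|x-G|\le\varepsilon$ and, with high probability, $\|Y-[G]\|_2\le\varepsilon$. By Lemma~\ref{lem:clt}, such a limit is unique and $\tau_N([1_b]Y)\to\langle x,1_b\rangle$. On a block of types $a\neq b$, this is the previous notion of limit, applied to $\sqrt NY$.

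A \emph{polynomial} $q$ is a non-commutative polynomial in operators $\sS_P$, for prime diagrams $P$, and in multiplications by grounded one-root diagrams $V$. Substituting $[P]$ and $[V]$ gives a matrix $q_N$.

\begin{proof}[Proof of Proposition~\ref{prop:fock}]
Let $G$ be connected with two roots. Let $u$ be the first vertex after the first root that lies on every path between the roots. Cutting at the first root and at $u$ gives a unique decomposition $G=V\cdot(P\circ G')$. Here $V$ is the part attached only to the first root, with its decoration, $P$ is prime, and $G'$ is connected. The diagram $G'$ has one root if $u$ is the second root of $G$. Isomorphisms preserve this decomposition. By \eqref{eq:inner}, for $P$ of types $(a,b)$ and $d=(d_a)$ a function of $\xi_1$ with all moments finite,
\begin{equation}\label{eq:rel}
\sC_{P'}^*\,d\,\sC_P=\kappa_b^{-1}\,\EE[d_a]\,\langle P,P'\rangle\,1_b,\qquad\sC_P^*\,d\,\Omega=0 .
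\end{equation}
In particular $\|\sC_P\|=\kappa_b^{-1/2}|P|$.

Left multiplication by $[P]$ or $[V]$ preserves negligible combinations. Starting from $[\Omega]=I_N$, Lemma~\ref{lem:prime} and the product rule therefore give, for every polynomial,
\begin{equation}\label{eq:word}
q_N=[q\Omega]+\text{a negligible combination}.
\end{equation}
Hence $q_N\lt q\Omega$ and $\tau_N(q_N)\to\tau(q)$ in probability.

By \eqref{eq:rel}, $\tau(d_0\sS_{P_1}d_1\cdots\sS_{P_m}d_m)$ is a sum over non-crossing pairings. Each term is a product of constants, of inner products $\langle P_j^\T,P_k\rangle$, and of expectations of products of the $d_j$. It is thus continuous in the $d_j$ for the $L^{m+1}$ norm. When the $d_j$ are diagram sums it is a limit of normalized traces, so it is invariant under cyclic permutations. By density this holds for bounded $d_j$, and $\tau$ is a trace on $\cM$.

Since $V\cdot(P\circ G')=V\sS_PG'-V\partial_PG'$, induction on the number of vertices shows that every connected diagram equals $q\Omega$ for a polynomial $q$. By the same continuity, $q\Omega$ lies in the closure of $\cM\Omega$. So $\Omega$ is a cyclic trace vector, hence separating. This gives faithfulness and the unitary. Finally $q_N^\T=(q^*)_N$ for real $q$, and $[G]^\T=[G^\T]$. Uniqueness of limits gives $(q\Omega)^\T=q^*\Omega$.
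\end{proof}

\begin{lemma}[Functional calculus]\label{lem:fc}
Let $Y$ be real symmetric and let $x\in L^2(\cM,\tau)$ be self-adjoint. Suppose that for every $\varepsilon>0$ there is a polynomial $q$ such that $|x-q|\le\varepsilon$ and, with high probability, $Y-q_N=R+E$ with ${\rm rank}\,R\le\varepsilon N$ and $\|E\|_2\le\varepsilon$. Then $\psi(Y)\lt\psi(x)$ for every bounded continuous $\psi$.
\end{lemma}

\begin{proof}
We may take $q$ self-adjoint. Truncate each of its factors $V$, and each $V_N$, at a large constant level. By H\"older's inequality this changes $q$ little in $L^2$. By Lemma~\ref{lem:clt} it changes $q_N$ by a matrix whose rank is a small fraction of $N$. So the hypothesis holds with truncated polynomials, for which $q$ is a bounded operator.

Every truncated polynomial satisfies $q_N\lt q$. To see this, approximate each truncated factor by a diagram sum in $L^m$, where $m$ is twice the degree. By Lemma~\ref{lem:clt}, the corresponding diagonal matrices are close in $\|\cdot\|_m$. The norms $\|[P]\|_m$ converge by \eqref{eq:word}. H\"older's inequality and \eqref{eq:word} then give the claim.

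In particular, the moments of the spectral measure of $q_N$ converge to those of the compactly supported law of $q$. Let $\pi$ be a polynomial in one variable within $\delta$ of $\psi$ on the spectrum of $q$. Then $\|\psi(q_N)-\pi(q_N)\|_2\to|\psi(q)-\pi(q)|\le\delta$, and $\pi(q_N)\lt\pi(q)$. Hence $\psi(q_N)\lt\psi(q)$.

Take $\psi(\lambda)=(\lambda-z)^{-1}$ with $z\notin\RR$. By Lemma~\ref{lem:pert}, $\|\psi(Y)-\psi(q_N)\|_2$ and $|\psi(x)-\psi(q)|$ are $O(\sqrt\varepsilon)$. So the conclusion holds for resolvents, and by uniform approximation for all $\psi\in C_0(\RR)$. Taking traces, the spectral measure of $Y$ converges to the law of $x$, which is a probability measure. The resulting tightness extends the conclusion to bounded continuous $\psi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:spectrum}]
Approximate $F$ by a diagram sum. Its disconnected part has the form $\sum_{j\le m}U_j(\xi_1)V_j(\xi_2)$, and its connected part is $q\Omega$ for a polynomial $q=1_aq1_b$. Put $u_j=(U_j)_N$ and $v_j=(V_j)_N$. By Theorem~\ref{th:calculus}(i) and \eqref{eq:word}, we can arrange that, with high probability,
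\begin{equation}\label{eq:approx}
|Z-\tilde Z|\le\varepsilon,\qquad\tilde Z=\sum_{j\le m}u_jv_j^\T+\sqrt N\,q_N,\qquad\Big|\bar F-\sum_jU_jV_j\Big|\le\varepsilon,\qquad|F^\circ-q|\le\varepsilon .
\end{equation}
Moreover $\|q_N\|^4\le N\|q_N\|_4^4$, so $\|q_N\|=O(N^{1/4})$ with high probability.

After division by $\sqrt{n_an_b}$, the matrix $Z$ is therefore within $O(\varepsilon)$ of $\sum_ju_jv_j^\T$ in operator norm. The singular values of the latter are continuous functions of the Gram matrices of the $u_j$ and of the $v_j$, which converge by Lemma~\ref{lem:clt}. This proves (i).

By \eqref{eq:approx}, Lemma~\ref{lem:fc} applies to $Y=(Z+Z^\T)/\sqrt N$ and $x=F^\circ+F^{\circ*}$, where $Z$ is embedded as the block $(a,b)$. The trace of the block $(b,b)$ of $\psi(Y^2/\kappa_a)$ gives (ii). The block $(a,b)$ of $\psi(Y)$ gives (iii).
\end{proof}

\subsection{The trained network}

\begin{proof}[Proof of Theorem~\ref{th:perf}]
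For $l\ge2$, put $M^l=\sqrt{n_{l-1}}(W^l-W_0^l)$. Then
\[
\frac{W^l\Sigma^{l-1}}{\sqrt{n_{l-1}}}=\frac{W_0^l\Sigma^{l-1}}{\sqrt{n_{l-1}}}+\frac{M^l\Sigma^{l-1}}{n_{l-1}},\qquad
\frac{(W^l)^\T D^l}{\sqrt{n_{l-1}}}=\frac{(W_0^l)^\T D^l}{\sqrt{n_{l-1}}}+\frac{n_l}{n_{l-1}}\,\frac{(M^l)^\T D^l}{n_l},
\]
and \eqref{eq:gd} changes $M^l$ by $-\eta D^l(\Sigma^{l-1})^\T/T$. In each sum, the first term is covered by rule (iv) of Theorem~\ref{th:calculus} and the second by rule (iii). The output and the updates of $M^l$ and $\beta$ are also covered by (iii). The products $W^1\diag(\chi)\Xi/\sqrt p$ and $D^1\Xi^\T/\sqrt T$ are transposes of products covered by (iv). In each product of two matrices, the three types are distinct.

The labels are obtained from (iv) and (ii), and $\beta r^\T$ from (i). The remaining operations are entry-wise: $\sigma$, multiplication by the bounded $\chi$, and $(h,z)\mapsto\sigma'(h)z$. They are continuous with linear growth, so (ii) applies. Induction on the operations gives \eqref{eq:pass} and \eqref{eq:step}. The errors converge by the first assertion of (ii).
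\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:net}]
(i) Combine Theorems~\ref{th:spectrum} and~\ref{th:perf}.

(ii) The matrices $B^l$ have limits, by the previous proof. Up to convergent scalars, $K$ is thus a finite sum of terms $(Z^\T Z/N)\odot(Z'^\T Z'/N)$, where $Z,Z'$ have limits. (For the first term, take for $Z'$ a matrix of ones.) So $K=J^\T J$, where the column $J_\mu$ is the direct sum of the tensors $Z_\mu\otimes Z'_\mu/N$. Replace each $Z,Z'$ by its approximation \eqref{eq:approx}, and call the result $\tilde K=\tilde J^\T\tilde J$. By the Cauchy--Schwarz inequality, the trace norm of $J-\tilde J$ is at most $\sum_\mu\|J_\mu-\tilde J_\mu\|\le C\varepsilon N$. By Lemma~\ref{lem:pert}, the singular value distributions of $J$ and $\tilde J$ are within $O(\varepsilon)$ in bounded Lipschitz distance. This metric is complete, so it suffices to prove (ii) for $\tilde K$.

We have $\tilde Z^\T\tilde Z/N=A+E+Q$, where $A=\sum_{j,k}\langle U_j,U_k\rangle v_jv_k^\T$ and $Q=q_N^\T q_N$. The remainder $E$ is a sum of boundedly many matrices $v_je^\T$ or $ev_j^\T$ with $|e|\to0$ in probability, because $|q_N^\T u_j/\sqrt N|=O(N^{-1/4})$. Decompose $\tilde Z'$ likewise. The entry-wise product then consists of the following terms and their symmetric counterparts.
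\begin{itemize}
\item $(A+E)\odot(A'+E')$ has bounded rank.
\item $A\odot Q'=\sum_{j,k}\langle U_j,U_k\rangle[V_j]\,Q'\,[V_k]$ is the value of a polynomial.
\item $\|E\odot Q'\|_1\to0$, since $\|[V_j]Q'\diag(e)\|_1\le\|[V_j]Q'\|_2\,|e|$.
\item By \eqref{eq:word}, the off-diagonal entries of $Q,Q'$ are $O(N^{-1/2})$ in $L^4$. Their diagonals are diagram sums $V,V'$ up to negligible combinations. Hence $\|Q\odot Q'-[V][V']\|_2\to0$.
\end{itemize}
A matrix with $\|\cdot\|_1\le\varepsilon^2$ is the sum of one of rank at most $\varepsilon N$ and one of norm at most $\varepsilon$. So Lemma~\ref{lem:fc} applies to $\tilde K$, with $x$ a polynomial. The spectral measure of $\tilde K$ converges to the law of this polynomial under $\kappa_s^{-1}\tau(1_s\,\cdot)$.

(iii) Since $|W^l_t-W^l_0|\to0$, these two matrices have the same limit, and hence the same limiting spectral measure. For the outliers, pass to symmetric dilations. Write those of $W^l_t/\sqrt{n_{l-1}}$ and $\mathsf A$ as $Y_N+R_N$ and $\mathsf Y+\mathsf R$, where $Y_N$ and $\mathsf Y$ come from $W_0^l$. With $\lambda_+=1+\sqrt{\kappa_l/\kappa_{l-1}}$, we have $\|\mathsf Y\|\le\lambda_+$ by the norms of $\sC_W$ and $\sC_{W^\T}$, and $\|Y_N\|\to\lambda_+$ by Lemma~\ref{lem:norm}.

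By \eqref{eq:step}, $\sM^l_t$ is a function of $(\xi_1,\xi_2)$, and $\mathsf R$ is compact. Choose $\varepsilon$ so that $[\lambda-3\varepsilon,\lambda+3\varepsilon]$ lies above $\lambda_+$ and misses the spectrum of $\mathsf Y+\mathsf R$. Apply \eqref{eq:approx} to $M_t^l$, with $q=0$. This gives one-root diagram sums $U_j$ and a symmetric matrix $\Lambda$ such that, with high probability,
\[
\Big\|\mathsf R-\sum_{j,k}\Lambda_{jk}U_j\langle U_k,\cdot\rangle\Big\|\le\varepsilon,\qquad\Big\|R_N-\frac1N\sum_{j,k}\Lambda_{jk}u_ju_k^\T\Big\|\le\varepsilon .
\]
For $\lambda'=\lambda\pm\varepsilon$, the Neumann series and Theorem~\ref{th:calculus} give
\[
\tfrac1Nu_j^\T(\lambda'-Y_N)^{-1}u_k\to\langle U_j,(\lambda'-\mathsf Y)^{-1}U_k\rangle .
\]
Neither value of $\lambda'$ is an eigenvalue of the finite rank perturbation of $\mathsf Y$. By Lemma~\ref{lem:inertia}, the two finite rank perturbations therefore have the same number of eigenvalues above $\lambda'$, with high probability. Weyl's inequality gives the claim.

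\emph{Independence of the entry laws.} Call a diagram plain if each of its edges is decorated by the entry of the seed joining the two types. Inner products of plain diagrams involve the seeds only through their variances. The closed spans of plain diagrams are preserved by $\sS_W$, by $\star$, by outer products and by multiplication by $\chi$. The other entry-wise maps are applied only to vectors, or on pairs of types joined by no seed. There the closed span is the whole $L^2$ space of the marks of the roots and of the plain $\gamma_C$, so it is preserved too. The recursion thus takes place among plain diagrams, whose law and whose operator moments \eqref{eq:rel} do not depend on the entry laws.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tails}]
We compute at $t=0$. In the forward pass, each seed multiplies diagrams that do not contain it, so the adjoint terms vanish. Since $\sigma$ is odd, induction shows that $\sH^l$ is a Gaussian variable of variance $q_l$ belonging to $\xi_{12}$. Hence $\mathsf r=-\mathsf y$. The backward pass commutes with multiplication of the columns by $\mathsf y$, so $\sD^l=-\mathsf y(\xi_2)\sB^l$, where $B^l\lt\sB^l$.

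We claim that $\sB^l=\sigma'(\sH^l)(\mathsf g_l+\mathsf u_l)$, where $\mathsf g_L=\mathsf b$ and $\mathsf u_L=0$. For $l<L$, the variables $\mathsf g_l$ and $\mathsf u_l$ are Gaussian with variances $\alpha_l$ and $\rho_l$, and they belong to $\xi_1$ and $\xi_{12}$ respectively. Their pieces meet the first root through a vertex of type $l+1$, so they are independent of $\sH^l$.

Assume this for $l$, and put $\Pi_l=\sigma'(\sH^l)-b_l$. Then
\begin{equation}\label{eq:B}
\bar\sB^l=b_l\mathsf g_l,\qquad(\sB^l)^\circ=b_l\mathsf u_l+\mathsf g_l\Pi_l+\mathsf u_l\Pi_l .
\end{equation}
Since $\sigma'$ is even, the first root of each diagram of $\sB^l$ has an even number of neighbors of type $l-1$. So $\sC^*_{W_0^l}\sB^l=0$. The images of the two parts in \eqref{eq:B} under $\kappa_{l-1}^{-1/2}\sC_{(W_0^l)^\T}$ are then $\mathsf g_{l-1}$ and $\mathsf u_{l-1}$, with the stated variances. This proves the claim.

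The variables $\Pi_l$ and $\mathsf u_l\Pi_l$ contain only Hermite components of degree at least two. They are orthogonal primes, of variances $v_l$ and $v_l\rho_l$. As operators,
\begin{gather*}
(\sB^l)^\circ=b_l\kappa_l^{-1/2}\,\sS_{W_0^{l+1}}^*(\sB^{l+1})^\circ+\mathsf g_l\sS_{\Pi_l}+\sS_{\mathsf u_l\Pi_l},\\
\sW_1^\circ=\sS_{W_0^1}+\eta\kappa_s^{-1/2}(\sB^1)^\circ\,\mathsf y\,\sS_\Xi^*,
\end{gather*}
where the first term of $(\sB^l)^\circ$ is absent for $l=L$. By Section~\ref{sec:ge} and Lemma~\ref{lem:fc}, substituting independent Gaussian matrices for the primes gives a matrix with the same limiting singular value distribution. The signs $\mathsf y$ and $\mathsf b$ can be absorbed into $\tilde\Xi$ and $\Gamma_L$, which gives the stated model.

If $L=1$, all the operators above are bounded. Let $L\ge2$. By \eqref{eq:rel}, the conditional expectation of $\sW_1^\circ\sW_1^{\circ*}$ onto $\cD$ is
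\[
\kappa_0\big(1+\eta^2(b_1^2\rho_1+v_1\rho_1+v_1\mathsf g_1^2)\big)1_1 .
\]
It is unbounded, because $v_1>0$ and $\mathsf g_1$ is Gaussian with variance $\alpha_1>0$. So $\sW_1^\circ$ is unbounded. Since $\tau$ is faithful, $\nu_{\sW_1}$ has unbounded support.
\end{proof}

\section{Concluding Remarks}\label{sec:conclusion}

The limit of a matrix is both a random variable and an operator. The first reading handles entry-wise non-linearities and the second handles spectra. The two can be combined through any fixed number of steps because all the operations of backpropagation are continuous for the normalized Frobenius norm.

This norm also sets the limits of the method. It does not see a perturbation of $Z/\sqrt N$ that has bounded rank and bounded norm. We therefore do not locate the outliers of order one of the first layer or of the Gram matrices. For the same reason we do not compute the error of a ridge readout refitted on the trained features, which \cite{Dandi} obtain after one step. Our data are random, whereas \cite{LLC} allow deterministic data for untrained networks. Finally, the approximation argument gives no rate of convergence, so a depth or a number of steps growing with the dimension remains open.

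\appendix
\section{Intermediary Lemmas}

\begin{lemma}[{Wick products \cite[Chapters~2--3]{Ja}}]\label{lem:wick}
The polynomials in a Gaussian family are spanned by its Wick products. They are dense in $L^m$ of the $\sigma$-field it generates, for $m<\infty$. The product of two Wick products is the sum, over partial pairings of the factors of the first with those of the second, of the covariances of the pairs times the Wick product of the unpaired factors.
\end{lemma}

\begin{lemma}[{Norm of a seed \cite{YBK}}]\label{lem:norm}
A seed of types $(a,b)$ satisfies $\|W\|/\sqrt N\to(\EE w^2)^{1/2}(\sqrt{\kappa_a}+\sqrt{\kappa_b})$ in probability.
\end{lemma}

\begin{lemma}[{Perturbation inequalities \cite{Bh,FK}}]\label{lem:pert}
The norms $\|\cdot\|_m$ satisfy H\"older's inequality, for matrices and in $(\cM,\tau)$. In both settings, for self-adjoint $A,B$ and $z\notin\RR$,
\[
\|(A-z)^{-1}-(B-z)^{-1}\|_2\le|\Im z|^{-2}\|A-B\|_2 .
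\]
For matrices, the left side is also at most $2|\Im z|^{-1}({\rm rank}(A-B)/N)^{1/2}$. The ordered singular values of two matrices $J,\tilde J$ of equal size satisfy $\sum_k|s_k(J)-s_k(\tilde J)|\le\sum_ks_k(J-\tilde J)$.
\end{lemma}

\begin{lemma}[Finite rank perturbations]\label{lem:inertia}
Let $Y$ be self-adjoint on a Hilbert space $\mathcal H$, let $U:\RR^m\to\mathcal H$ be linear, and let $\Lambda$ be a symmetric $m\times m$ matrix. For $\lambda>\|Y\|$, put $\Gamma=U^*(\lambda-Y)^{-1}U$. The numbers of eigenvalues of $Y+U\Lambda U^*$ above $\lambda$ and equal to $\lambda$ are the numbers of eigenvalues of $\Gamma^{1/2}\Lambda\Gamma^{1/2}$ above $1$ and equal to $1$.
\end{lemma}

\begin{proof}
With $V=(\lambda-Y)^{-1/2}U$, the operator $Y+U\Lambda U^*-\lambda$ is congruent to $V\Lambda V^*-1$. The non-zero eigenvalues of $V\Lambda V^*$ are those of $\Gamma^{1/2}\Lambda\Gamma^{1/2}$.
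\end{proof}

\end{document}
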